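\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\setlist[enumerate]{label=$(\roman*)$}
\newtheorem{theoalph}{Theorem}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\hv}{\widehat{v}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\SL}{SL}

\title[Quantum unique ergodicity on the supersingular locus]{$p$-Adic distribution of zeros of Hecke eigenforms:\\ quantum unique ergodicity on the supersingular locus}
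\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a prime number $p$, this paper locates the zeros of Hecke eigenforms on the modular curves over $\Cp$ of level prime to $p$.
The complex zeros of cuspidal eigenforms of growing weight $k$ equidistribute with respect to the hyperbolic measure.
The $p$-adic zeros concentrate instead at two Berkovich points of each supersingular residue disc, in proportions prescribed by the valuation of the eigenvalue of $T_p$.
Only $O(\log k)$ of them stay away from these points.
A similar result holds for overconvergent eigenforms of growing slope.
The proofs compare upper and lower bounds for the Wronskian of the $p+1$ Hecke translates of the form.
There are also consequences over $\C$.
For example, an eigenform of level one has $O(\log k)$ zeros of multiplicity greater than two and $O(\log k)$ zeros at CM points, both counted with multiplicity.
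\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Three natural families of finite sets equidistribute on the complex modular curve: Hecke orbits \cite{COU01}, CM points \cite{Duk88}, and the zeros of cuspidal Hecke eigenforms of growing weight.
Rudnick \cite{Rud05} deduced the last statement from holomorphic quantum unique ergodicity, which is a theorem of Holowinsky and Soundararajan \cite{HS10}.
Herrero, Menares, and Rivera-Letelier found the $p$-adic counterparts of the first two statements \cite{HMR20,HMR21}.
This paper establishes the $p$-adic counterpart of the third, for every prime number $p$ and every level prime to $p$.

For CM points and Hecke orbits, each $p$-adic limit measure is either the Dirac mass at the Gauss point or a measure carried by classical points.
The zeros of eigenforms behave in neither way.
They accumulate at finitely many Berkovich points of the supersingular locus, and the limit measure remembers the slope of the form.
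The error term is only logarithmic in the weight.
For this reason the result also gives information on complex zeros that goes beyond what has been deduced from the Lindel\"of hypothesis.

Some notation is needed to state the results.
Let $p$ be a prime number and let $\ord$ be the valuation on $\Cp$ with $\ord(p)=1$.
Fix an integer $N\ge5$ not divisible by $p$.
Forms of smaller level prime to $p$ are included, by passing to a multiple of the level.
Denote by $X$ the modular curve $X_1(N)$ over $\Cp$, cusps included, viewed as a Berkovich space.
Its smooth model determines a \emph{Gauss point} $\xi$, a partition of $X\smallsetminus\{\xi\}$ into residue discs, and a norm on the Hodge bundle $\omega$.
For a section $g$ of a power of $\omega$, put
\[
\val_x(g):=-\log_p\|g(x)\|,
\]
and denote by $n(g,U)$ the number of zeros of $g$ in a set $U$, counted with multiplicity.

Let $S$ be the set of supersingular points of the special fiber and let $D_s$ be the residue disc of $s\in S$.
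On a Zariski neighborhood of $s$ in the model, choose a generator $e_s$ of $\omega$ and a function $t_s$ such that $t_se_s^{p-1}$ lifts the Hasse invariant.
The Hasse invariant has simple zeros, so $t_s$ identifies $D_s$ with the open unit disc, and $\#S=(p-1)\deg\omega$.
\emph{Katz's valuation} is the continuous function $v\colon X\to[0,1]$ that equals $\min\{1,-\log_p|t_s|\}$ on $D_s$ and vanishes outside the supersingular discs.
For $r\in(0,1)$, let $\xi_s(r)$ be the boundary point of the closed disc $D_s\cap\{v\ge r\}$, and put $\xi_s(0):=\xi$.
Finally, put
\[
a:=\frac1{p+1},\qquad b:=\frac p{p+1},\qquad \Xi:=\{\xi_s(a),\xi_s(b) : s\in S\}.
\]

\subsection{Equidistribution of zeros in growing weight}

A \emph{$T_p$-eigenform} is a nonzero modular form $f\in H^0(X,\omega^k)$ of weight $k\ge2$ such that $T_pf=\lambda f$ for some $\lambda\in\Cp$.
It need not be cuspidal, nor an eigenvector of the other Hecke operators.
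Its \emph{slope} is $h:=\ord(\lambda)\in[0,+\infty]$, and its \emph{normalized slope} is
\[
\theta(f):=\min\left\{1,\frac{(p+1)h}{k}\right\}.
\]
For $\theta\in[0,1]$, define a probability measure on $X$ by
\[
\mu_\theta:=\frac1{\#S}\sum_{s\in S}\left(\theta\,\delta_{\xi_s(a)}+(1-\theta)\,\delta_{\xi_s(b)}\right).
\]

\begin{theoalph}[Equidistribution of zeros]\label{t:zeros}
Let $U$ be a subset of $X$ whose topological boundary is disjoint from $\Xi$.
There is a constant $C$ such that every $T_p$-eigenform $f$, of any weight $k\ge2$, satisfies
\[
\left|\frac{n(f,U)}{n(f,X)}-\mu_{\theta(f)}(U)\right|\le C\,\frac{\log k}{k}.
\]
Moreover, if $(f_j)_{j=1}^\infty$ is a sequence of $T_p$-eigenforms whose weights tend to $\infty$ and $\theta(f_j)\to\theta$, then the normalized counting measure of the zeros of $f_j$ converges weakly to $\mu_\theta$.
\end{theoalph}

For example, take $p=2$ and a form $f$ of level one, so that $f$ has about $k/12$ zeros on the $j$-line.
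In this case $\ord(j)=12v$ wherever $0<v<1$.
Fix $\varepsilon\in(0,2)$.
By Theorem~\ref{t:zeros}, the number of zeros with $|\ord(j)-4|<\varepsilon$ is $\min\{k/12,h/4\}+O(\log k)$, and all but $O(\log k)$ of the other zeros satisfy $|\ord(j)-8|<\varepsilon$.

Theorem~\ref{t:zeros} is deduced from a formula for the size of $f$, which plays the role of mass equidistribution.
For a point $x$ of a residue disc with coordinate $t$, put $\rad(x):=\inf_{c\in\Cp}|(t-c)(x)|$ and $\rho(x):=-\log_p\rad(x)$.
Put also $\rho(\xi):=0$.
Thus $\rho$ is the hyperbolic distance to $\xi$, and it is infinite exactly at the classical points.
For $\theta\in[0,1]$, put
\[
\psi_\theta(r):=\frac{\theta\min\{r,a\}+(1-\theta)\min\{r,b\}}{p-1}.
\]

\begin{theoalph}[Size of an eigenform]\label{t:size}
There is a constant $C$, depending only on $p$ and $N$, with the following property.
For every $T_p$-eigenform $f$ of weight $k$, scaled so that $\val_\xi(f)=0$, and every $x\in X$,
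\[
-C\log k\le \val_x(f)-k\,\psi_{\theta(f)}(v(x))\le C(1+\rho(x))\log k.
\]
\end{theoalph}

\subsection{Applications to complex zeros}

For a holomorphic function $f$ on the upper half-plane $\HH$, denote by $\mult_z(f)$ its order of vanishing at $z$.

\begin{theoalph}\label{t:complex}
Let $M\ge1$ be an integer not divisible by $p$.
There is a constant $C$ such that every nonzero complex modular form $f$ of weight $k\ge2$ for $\Gamma_1(M)$ that is an eigenvector of $T_p$ satisfies
\[
\sum_{z\in\Gamma_1(M)\backslash\HH}\max\{0,\mult_z(f)-p\}\le C\log k
\quad\text{and}\quad
\sum_{\substack{z\in\Gamma_1(M)\backslash\HH\\ z\text{ a CM point}}}\mult_z(f)\le C\log k.
\]
\end{theoalph}

In particular, every zero has multiplicity $O(\log k)$.
In odd level one can take $p=2$, so all but $O(\log k)$ of the zeros of a Hecke eigenform are simple or double.
For instance, a Hecke eigenform of level one has at least $k/24-O(\log k)$ distinct zeros.
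The second sum runs over the CM points of all discriminants at once.

\subsection{Equidistribution of zeros in growing slope}

In a fixed weight $k\in\Z$, the analog of a Maass form of large eigenvalue is an overconvergent eigenform of large slope.
Here an \emph{overconvergent eigenform} is a cuspidal overconvergent modular form of weight $k$ and tame level $\Gamma_1(N)$, with $q$-expansion $q+\cdots$, that is an eigenvector of all the Hecke and diamond operators and whose $U_p$-eigenvalue $\lambda$ is nonzero.
Its slope is $h:=\ord(\lambda)$.
Such a form extends analytically to $\{v<b\}$; see \cite[Section~5]{Buz03}.

\begin{theoalph}\label{t:overconvergent}
Fix $k\in\Z$.
Let $U$ be a subset of $X$ whose closure is contained in $\{v<b\}$ and whose boundary is disjoint from $\Xi$.
There is a constant $C$ such that every overconvergent eigenform $f$ of weight $k$ and slope $h\ge2$ satisfies
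\[
\left|n(f,U)-\frac{p+1}{p-1}\,h\cdot\#\{s\in S:\xi_s(a)\in U\}\right|\le C\log h.
\]
\end{theoalph}

Hence, for each $r\in(a,b)$, the zeros in $\{v\le r\}$ equidistribute with respect to the single measure $\mu_1$ as $h\to\infty$.

\subsection{Notes and references}

The complex zeros of Eisenstein series of level one lie on an arc \cite{RSD70}, and those of cuspidal eigenforms spread over the whole modular curve.
No such distinction appears in Theorem~\ref{t:zeros}.
Lester, Matom\"aki, and Radziwi{\l}{\l} made Rudnick's theorem effective \cite[Theorems~1.1 and~1.2]{LMR18}.
Their estimates bound the multiplicity of a zero at a given point by $k/(\log k)^c$ for a small $c>0$, and by $k^{3/4+\varepsilon}$ under the generalized Lindel\"of hypothesis.

There are only finitely many systems of Hecke eigenvalues modulo $p$ in a given level \cite{Joc82,Edi92}.
It follows that all but boundedly many zeros of a normalized cuspidal Hecke eigenform have supersingular reduction; see \cite{Gek01} for related observations on Eisenstein series.
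This does not locate the zeros inside the residue discs.
In particular, it leaves open whether they escape to the Gauss point, as supersingular CM points do when the power of $p$ in their conductor grows \cite{HMR20}.

For Eisenstein series evaluated at supersingular curves over an unramified base, a lower bound with the main term $kp/(p^2-1)$ of Theorem~\ref{t:size} is due to Katz \cite{Kat81}.
The slope $k/(p+1)$, at which the measure $\mu_{\theta(f)}$ stops moving, is the threshold that Gouv\^ea observed in his tables of slopes \cite{Gou01}.

Calegari \cite{Cal13} developed the analogy between $U_p$ and the Laplacian, and raised the problem of finding a $p$-adic form of quantum unique ergodicity.
For $p=2$, tame level one, and weight zero, Loeffler \cite{Loe07} described the overconvergent eigenforms explicitly on an annulus around $v=1/2$.

The shape of the lower bound for Wronskians in Lemma~\ref{l:general-lower} is suggested by the bounds of Dwork and Robba \cite{DwR80} and by the order sequences of St\"ohr and Voloch \cite{SV86}.
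Playing a Wronskian against a count of degrees is a classical device in value distribution theory and Pad\'e approximation.

This paper does not treat levels divisible by $p$.
It does not decide whether the error $O(\log k)$ is optimal, or whether most zeros are simple.

\subsection{Strategy and organization}

The form $pT_pf$ is a sum of $p+1$ forms of level $Np$, which are permuted by $\SL_2(\Fp)$.
Their Wronskian $W$, suitably normalized, descends to $X$.
So the norm of $W$ cannot increase as one moves into a supersingular disc.
The eigenvalue equation allows one of the $p+1$ forms to be replaced by $f$, and this gives an upper bound for $W$ at $\xi_s(a)$.
The point $\xi_s(b)$ has a single preimage in full level $p$.
This forces the forms to be almost orthogonal there, and gives a lower bound for $W$ at $\xi_s(b)$.
After averaging over $s$, the two bounds are compatible only if almost all the zeros of $f$ lie at or beyond the circles $v=a$.
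Since the total number of zeros is known, every inequality used must be an equality up to $O(\log k)$.
These equalities, together with a second Wronskian that detects $\lambda$, determine the size of $f$.

Section~\ref{s:preliminaries} recalls the geometry of $T_p$ over a supersingular disc.
Section~\ref{s:Wronskians} bounds Wronskians from above and below.
Section~\ref{s:segments} computes the size of an eigenform at the points $\xi_s(r)$.
Section~\ref{s:proofs} passes to arbitrary points and proves Theorems~\ref{t:zeros}, \ref{t:size}, and~\ref{t:complex}.
Section~\ref{s:overconvergent} proves Theorem~\ref{t:overconvergent}.

\section{Preliminaries}\label{s:preliminaries}

Unless another dependence is indicated, the letter $C$ and the constants implicit in $O(\cdot)$ depend only on $p$ and $N$.
The value of $C$ may change from line to line.
See \cite{BR10,BPR13} for Berkovich discs, annuli, and curves.

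\subsection{Zeros and norms}

Put $\hv:=\min\{v,b\}$.
For $x\in D_s$ put $x^*:=\xi_s(\hv(x))$, and for $x$ outside the supersingular discs put $x^*:=\xi$.
If $x\ne x^*$, let $D(x)$ be the connected component of $X\smallsetminus\{x^*\}$ containing $x$.
It is an open disc with boundary point $x^*$, and $\hv$ is constant on it.
The \emph{excess} of a section $g$ at $x$ is
\[
E_g(x):=\val_x(g)-\val_{x^*}(g).
\]
The next lemma collects standard consequences of the Weierstrass preparation theorem.

\begin{lemma}\label{l:Jensen}
Let $g$ be a nonzero analytic section of $\omega^k$ on a connected open subset $\Omega$ of $X$, and put $u_s(r):=\val_{\xi_s(r)}(g)$.
\begin{enumerate}
\item Let $r\in(0,1)$.
If $\Omega$ contains $D_s\cap\{v=r\}$, then $u_s$ is piecewise affine near $r$, and its slope drops at $r$ by $n(g,D_s\cap\{v=r\})$.
If $\Omega$ contains $D_s\cap\{v\ge r\}$, then the left and right derivatives of $u_s$ at $r$ are $n(g,D_s\cap\{v\ge r\})$ and $n(g,D_s\cap\{v>r\})$.
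\item Suppose that $\Omega$ contains $\{v=0\}$ and $\val_\xi(g)=0$.
Then $u_s$ is continuous at $0$, and its right derivative $u_s'(0)$ is the order at $s$ of the reduction of $g$.
In particular, $\sum_{s\in S}u_s'(0)\le k\deg\omega$.
\item Suppose that $x\ne x^*$, that $\rho(x)<\infty$, and that $\Omega$ contains $D(x)\cup\{x^*\}$.
Then
\[
0\le E_g(x)\le n(g,D(x))\,\rho(x).
\]
If $x$ is the boundary point of a closed disc $D'\subset D(x)$, then
\[
E_g(x)\ge n(g,D')\,(\rho(x)-\rho(x^*)).
\]
\end{enumerate}
\end{lemma}

Item $(iii)$ follows from the identity $E_g(x)=\sum_z\left(-\log_p|(t-t(z))(x)|-\rho(x^*)\right)$, where $z$ runs over the zeros of $g$ in $D(x)$ and $t$ is a coordinate on the residue disc.
This identity also gives $E_g(x)\ge0$ at classical points.

\subsection{The Hecke correspondence over a supersingular disc}

Let $X_0$ be the modular curve that classifies a point $(E,P)$ of $X$ together with a subgroup $H$ of $E$ of order $p$.
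Let $\pi_1,\pi_2\colon X_0\to X$ be the maps that forget $H$ and that divide by $H$.
Both have degree $p+1$ and are \'etale away from the cusps.
The isogeny $\phi\colon E\to E/H$ induces $\phi^*\colon\pi_2^*\omega\to\pi_1^*\omega$.
Write $p^{-\ell(x)}$ for the norm of $\phi^*$ at a point $x$ of $X_0$.

For $s\in S$, let $s'$ be the quotient of $s$ by the kernel of Frobenius.
The map $s\mapsto s'$ is a permutation of $S$.
The following description is due to Deligne and Rapoport \cite{DeR73} and to Katz and Lubin \cite[Theorem~3.10.7]{Kat73}; see \cite[Sections~3 and~4]{Buz03} and \cite{GK06}.

\begin{proposition}\label{p:annulus}
The set $\cA_s:=\pi_1^{-1}(D_s)=\pi_2^{-1}(D_{s'})$ is an open annulus.
It has a coordinate $z$ that identifies it with $\{p^{-1}<|z|<1\}$ and satisfies $|z|=p^{-\ell}$.
On $\cA_s$,
\[
\hv\circ\pi_1=\min\{p\ell,\,1-\ell\}
\quad\text{and}\quad
\hv\circ\pi_2=\min\{\ell,\,p(1-\ell)\}.
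\]
The subgroup $H$ is the canonical subgroup exactly where $\ell>a$.
\end{proposition}

For $r\in(0,1)$, let $\zeta_s(r)$ be the point of the skeleton of $\cA_s$ where $\ell=r$.
Denote by $\partial_s$ the derivation $d/dt_s$, both on $X$ and on its coverings.

\begin{lemma}\label{l:annulus}
For each $s\in S$, the following hold.
\begin{enumerate}
\item The map $\pi_2$ sends $\cA_s\cap\{\ell<b\}$ isomorphically onto $D_{s'}\cap\{v<b\}$, and $\pi_2(\zeta_s(r))=\xi_{s'}(r)$ for $r\in(0,b]$.
\item The map $\pi_1$ sends $\cA_s\cap\{\ell>a\}$ isomorphically onto $D_s\cap\{v<b\}$.
For $r\in(0,b)$, the preimages of $\xi_s(r)$ under $\pi_1$ are $\zeta_s(1-r)$ and $\zeta_s(r/p)$, with local degrees $1$ and $p$.
The only preimage of $\xi_s(b)$ is $\zeta_s(a)$.
\item For every nonclassical point $x\in\cA_s$ and every function $F$ analytic near $x$,
\[
|\partial_sF(x)|\le p^{2+\rho(\pi_1(x))}|F(x)|
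\quad\text{and}\quad
\rho(\pi_1(x))\le\rho(\pi_2(x))+2.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
An analytic function of absolute value $c|z|^d$ on an annulus, with $d\ne0$, is a finite map of degree $|d|$ onto an annulus, and the preimage of the skeleton is the skeleton.
Put $t:=t_s\circ\pi_1$.
Proposition~\ref{p:annulus} gives $|t_{s'}\circ\pi_2|=|z|$ on $\{\ell<b\}$, $|t|=|z|^p$ on $\{\ell<a\}$, and $|t|=|p/z|$ on $\{\ell>a\}$.
This proves $(i)$ and $(ii)$ for $r<b$.
The case $r=b$ follows because $\pi_1$ and $\pi_2$ are continuous and open.

The function $dt/dz$ has no zero on $\cA_s$, so its absolute value is a monomial in $|z|$.
On $\{\ell>a\}$ this absolute value is $|p/z^2|$.
Hence $|dt/dz|\ge p^{-1}$ on all of $\cA_s$.
Let $\rad(x)$ be the radius of $x$ in the coordinate $z$.
Cauchy's estimate reads $|(dF/dz)(x)|\le|F(x)|/\rad(x)$.
Applied to $t-c$ for all constants $c$, it gives $\rad(x)\le p\rad(\pi_1(x))$.
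In the other direction, $\rad(\pi_i(x))\le p\rad(x)$ for $i=1,2$.
This is trivial if $\rad(x)\ge p^{-1}$.
Otherwise it follows from the Schwarz lemma on the open disc of radius $p^{-1}$ that contains $x$, which lies in $\cA_s$.
These inequalities and $\partial_s=(dt/dz)^{-1}d/dz$ imply $(iii)$.
\end{proof}

\subsection{Full level $p$}

Let $\pi\colon Y\to X$ be the covering that classifies bases of $E[p]$ with a fixed Weil pairing.
The curve $Y$ is connected, and $\pi$ is Galois with group $G:=\SL_2(\Fp)$ and \'etale away from the cusps.
The pull-back of $\omega$ to $Y$, with its norm, is again denoted by $\omega$.
Put $\PP:=\Fp\cup\{\infty\}$, the set of lines in $\Fp^2$.
Each $L\in\PP$ defines a map $q_L\colon Y\to X_0$, which is the quotient by the stabilizer of $L$.

For a section $f$ of $\omega^k$ on $X$, or on part of $X$, define its \emph{translates} by
\[
f_L:=q_L^*\big((\phi^*)^{\otimes k}\,\pi_2^*f\big),\qquad L\in\PP.
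\]
The group $G$ permutes them as it permutes $\PP$.
For every $y$ over a supersingular disc,
\begin{equation}\label{eq:translate}
\val_y(f_L)=k\,\ell(q_L(y))+\val_{\pi_2(q_L(y))}(f).
\end{equation}
If $f$ is a modular form on $X$, then its translates are modular forms on $Y$, and
\begin{equation}\label{eq:Hecke}
\sum_{L\in\PP}f_L=p\,T_pf.
\end{equation}

\begin{lemma}\label{l:fixed}
The point $\xi_s(b)$ has a unique preimage $\eta_s$ in $Y$.
In particular, $G$ fixes $\eta_s$.
\end{lemma}

\begin{proof}
Let $y$ lie over a nonclassical point $x$.
The orbits of the stabilizer of $y$ on $\PP$ correspond to the points of $\pi_1^{-1}(x)$, and the size of an orbit is the local degree.
By Lemma~\ref{l:annulus}$(ii)$, each point over $\xi_s(r)$ with $r\in(0,b)$ is therefore fixed by an element of order $p$.
Since $G$ is finite and $Y$ is compact, letting $r\to b$ gives a point $\eta_s$ over $\xi_s(b)$ that is fixed by an element of order $p$.
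By Lemma~\ref{l:annulus}$(ii)$ again, the stabilizer of $\eta_s$ is transitive on $\PP$.
It thus contains all the subgroups of order $p$ of $G$, and these generate $G$.
Finally, $G$ is transitive on the fibers of $\pi$.
\end{proof}

For each $r\in[a,b]$, choose a point $y_s(r)$ of $Y$ over $\xi_s(r)$ with $q_\infty(y_s(r))=\zeta_s(1-r)$.
Then $y_s(b)=\eta_s$, and $q_i(y_s(r))=\zeta_s(r/p)$ for $i\in\Fp$.
Put $u_s(r):=\val_{\xi_s(r)}(f)$.
Wherever the translates are defined, \eqref{eq:translate} and Lemma~\ref{l:annulus}$(i)$ give
\begin{equation}\label{eq:on-segment}
\val_{y_s(r)}(f_\infty)=k(1-r)+u_{s'}(1-r)
\quad\text{and}\quad
\val_{y_s(r)}(f_i)=\frac{kr}p+u_{s'}\Big(\frac rp\Big)\quad(i\in\Fp).
\end{equation}

\section{Wronskians of modular forms}\label{s:Wronskians}

This section establishes an upper bound for Wronskians over the supersingular discs, and an almost matching lower bound at the points $\eta_s$.

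Let $\sgn$ be the sign of the action of $G$ on $\PP$.
For odd $p$ it is trivial, because $G$ is generated by elements of order $p$; in this case put $\Theta:=1$.
For $p=2$, let $\Theta$ be a square root of the discriminant form $\Delta$.
It is a form of weight $6$ on $Y$ on which $G$ acts by $\sgn$.
In both cases $\|\Theta\|=1$ over the supersingular discs.

For sections $g_1,\dots,g_m$ of $\omega^k$ on $Y$, or on part of $Y$, put
\[
\Wr(g_1,\dots,g_m):=\Theta\cdot\det\big(\partial_s^{\,i-1}(g_j/e_s^k)\big)_{i,j=1}^m\cdot e_s^{mk}\,(dt_s)^{m(m-1)/2}.
\]
This expression is unchanged if $e_s$ and $t_s$ are replaced by another local generator and another local parameter.
Through the Kodaira--Spencer isomorphism $\Omega^1(\mathrm{cusps})\cong\omega^2$, it is a section of a power of $\omega$, and it is a modular form on $Y$ if the $g_j$ are.
Over $D_s$ its norm is the absolute value of the determinant.
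If $\gamma\in G$ transforms $(g_1,\dots,g_m)$ by a constant matrix of determinant $\sgn(\gamma)$, then $\gamma$ fixes $\Wr(g_1,\dots,g_m)$.

\begin{lemma}[Upper bound]\label{l:upper}
Let $m\le p+1$, and let $y\in Y$ lie over a nonclassical point $x\in D_s$.
Suppose that each of $g_1,\dots,g_m$ is analytic near $y$ and is a pull-back under one of the maps $q_L$.
Then
\[
\val_y(\Wr(g_1,\dots,g_m))\ge\sum_{j=1}^m\val_y(g_j)-C(1+\rho(x)).
\]
\end{lemma}

\begin{proof}
Expand the determinant and apply Lemma~\ref{l:annulus}$(iii)$ repeatedly to each entry.
\end{proof}

\begin{proposition}[Lower bound]\label{p:lower}
Let $F$ and $g_L$, for $L\in\PP$, be nonzero rational sections of $\omega^k$ on $Y$.
Suppose that $G$ fixes $F$, that $G$ permutes the $g_L$ as it permutes $\PP$, and that $\sum_Lg_L=0$.
Suppose also that the polar divisors of $F/e_s^k$ and of the $g_L/e_s^k$ are bounded by one divisor of degree at most $n$, where $n\ge2$.
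Then, with all valuations taken at $\eta_s$,
\begin{align*}
\val(\Wr(F,g_\infty,g_1,\dots,g_{p-1}))&\le\val(F)+p\val(g_\infty)+C\log n,\\
\val(\Wr(g_\infty,g_1,\dots,g_{p-1}))&\le p\val(g_\infty)+C\log n.
\end{align*}
\end{proposition}

Two lemmas precede the proof.
Denote by $K$ the function field of $Y$, by $|\cdot|$ its absolute value at $\eta_s$, and by $\widetilde K$ the residue field.
By the semistable reduction theorem, the valuation ring of $K$ is the local ring of a model of $Y$ at the generic point of a reduced component of the special fiber.
Choose a function $\tau$ on the model that is \'etale at this point, and put $\partial:=d/d\tau$.
The operators $\partial^{[j]}:=\partial^j/j!$ then preserve the valuation ring, and they reduce to the Hasse derivatives of $\widetilde K$.
In particular, they have norm at most $1$.

\begin{lemma}\label{l:derivative}
If $\varphi\in K$ has degree at most $n$, where $n\ge1$, then $|\partial\varphi|\ge n^{-1}\dist(\varphi,\Cp)$.
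\end{lemma}

\begin{proof}
Suppose that $\varphi$ is not constant.
It maps $\eta_s$ to a point of type II of the projective line.
After composing $\varphi$ with an affine map, this point is the Gauss point.
Then $\dist(\varphi,\Cp)=1$, and the reduction $\widetilde\varphi$ is a nonconstant function of degree at most $n$.
Write $\widetilde\varphi=\chi^Q$, where $Q$ is a power of $p$ and $\chi$ is not a $p$-th power in $\widetilde K$.
Then $Q\le n$ and $\partial^{[Q]}\widetilde\varphi=(\partial\chi)^Q\ne0$.
Therefore
\[
1=|\partial^{[Q]}\varphi|=\left|Q^{-1}\partial^{[Q-1]}\partial\varphi\right|\le Q\,|\partial\varphi|\le n\,|\partial\varphi|.\qedhere
\]
\end{proof}

\begin{lemma}\label{l:general-lower}
For each $m\ge1$ there is $c_m>0$ with the following property.
If the polar divisors of $\varphi_1,\dots,\varphi_m\in K$ are bounded by one effective divisor $D$ of degree at most $n$, where $n\ge1$, then
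\[
\left|\det(\partial^{i-1}\varphi_j)_{i,j=1}^m\right|\ge c_m\,n^{-m(m-1)/2}\prod_{j=1}^m\dist\Big(\varphi_j,\sum_{i<j}\Cp\varphi_i\Big).
\]
\end{lemma}

\begin{proof}
Argue by induction on $m$.
The cases $m=1$ and $\varphi_1=0$ are trivial.
For $j\ge2$, put $\chi_j:=\partial(\varphi_j/\varphi_1)$.
The Wronskian determinant of $\varphi_1,\dots,\varphi_m$ is $\varphi_1^m$ times that of $\chi_2,\dots,\chi_m$.
The polar divisors of the $\varphi_j/\varphi_1$ are bounded by $D_1:=D+\operatorname{div}(\varphi_1)$, which is effective and has degree at most $n$.
So those of the $\chi_j$ are bounded by $2D_1+R$, where $R$ is the divisor of zeros of $d\tau$.
Lemma~\ref{l:derivative}, applied to the linear combinations of the $\varphi_i/\varphi_1$, gives
\[
\dist\Big(\chi_j,\sum_{1<i<j}\Cp\chi_i\Big)\ge\frac1{n|\varphi_1|}\dist\Big(\varphi_j,\sum_{i<j}\Cp\varphi_i\Big).
\]
Now apply the induction hypothesis to $\chi_2,\dots,\chi_m$, with $(2+\deg R)n$ in place of $n$.
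\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:lower}]
By Lemma~\ref{l:fixed}, the group $G$ preserves the norm $\|\cdot\|$ at $\eta_s$.
In particular, all the $g_L$ have the same norm.
Let $c$ and $c_L$ be constants with $c_0=0$, and put $g:=\sum_Lc_Lg_L$.
The first step is to prove
\begin{equation}\label{eq:orthogonal}
\max\left\{|c|\,\|F\|,\ \max_L|c_L|\,\|g_L\|\right\}\le p\,\|cF+g\|.
\end{equation}
The sum of the images of $cF+g$ under the elements of $G$ is $p(p^2-1)cF$.
Hence $\|cF\|$ and $\|g\|$ are both at most $p\|cF+g\|$.
The subgroup of order $p$ that fixes $L$ is simply transitive on $\PP\smallsetminus\{L\}$.
So the sum of the images of $g$ under this subgroup is
\[
\Big((p+1)c_L-\sum_{L'\in\PP}c_{L'}\Big)g_L.
\]
The coefficient of $g_L$ here thus has absolute value at most $\|g\|/\|g_\infty\|$.
Subtracting the coefficient for $L=0$ gives $|c_L|\,\|g_L\|\le\|g\|$, and \eqref{eq:orthogonal} follows.

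By \eqref{eq:orthogonal}, the distance from each of $F,g_\infty,g_1,\dots,g_{p-1}$ to the span of the others is at least $p^{-1}$ times its norm.
Replacing $\partial$ by $\partial_s$ multiplies a Wronskian determinant by a fixed power of $d\tau/dt_s$.
Both inequalities now follow from Lemma~\ref{l:general-lower}.
\end{proof}

\section{The size of an eigenform along the supersingular segments}\label{s:segments}

This section proves Theorem~\ref{t:size} at the points $\xi_s(r)$ with $r\in[0,b]$.
Let $f$ be a $T_p$-eigenform of weight $k$, eigenvalue $\lambda$, and slope $h$, with $\val_\xi(f)=0$.
Put
\[
\kappa:=\frac k{p-1},\qquad u_s(r):=\val_{\xi_s(r)}(f),\qquad \lambda':=\frac{p\lambda}{p+1},\qquad g_L:=f_L-\lambda'f.
\]
By Lemma~\ref{l:Jensen}, each $u_s$ is concave and nondecreasing, and the mean of the $u_s'(0)$ is at most $\kappa$.
By \eqref{eq:Hecke}, $\sum_Lg_L=0$.
So the modular form
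\[
W:=\Wr(f,f_\infty,f_1,\dots,f_{p-1})=\Wr(f,g_\infty,g_1,\dots,g_{p-1})
\]
is fixed by $G$, and it descends to $X$.
Put $w_s(r):=\val_{\xi_s(r)}(W)$.
By \eqref{eq:on-segment}, for $r\in[a,b]$ the sum of the valuations of $f,f_\infty,f_1,\dots,f_{p-1}$ at $y_s(r)$ is
\begin{equation}\label{eq:H}
H_s(r):=u_s(r)+k(1-r)+u_{s'}(1-r)+(p-1)\left(\frac{kr}p+u_{s'}\Big(\frac rp\Big)\right).
\end{equation}

\begin{proposition}\label{p:segments}
The form $W$ is nonzero.
For every $s\in S$, the following estimates hold uniformly in $r$.
\begin{enumerate}
\item For $r\in[a,b]$, both $w_s(r)$ and $H_s(r)$ are equal to $H_s(b)+O(\log k)$.
\item For $r\in[0,b]$, $u_s(r)=k\psi_{\theta(f)}(r)+O(\log k)$.
\end{enumerate}
\end{proposition}

The convexity argument behind this proposition is used again in Section~\ref{s:overconvergent}, so it is stated separately.

\begin{lemma}\label{l:convexity}
Let $k\in\Z$, $\kappa:=k/(p-1)$, and $\Lambda\ge0$.
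Let $(u_s)_{s\in S}$ be continuous concave functions on $[0,b]$ such that $u_s(0)=0$ and the mean of the $u_s'(0)$ is at most $\kappa$.
Define $H_s$ by \eqref{eq:H}, and suppose that $H_s(r)\le H_s(b)+\Lambda$ for all $s\in S$ and $r\in[a,b]$.
Then the following hold.
\begin{enumerate}
\item For $r\in[a,b]$, $H_s(r)=H_s(b)+O(\Lambda)$.
\item On each of the intervals $[0,a]$ and $[a,b]$, the function $u_s$ differs from its chord by $O(\Lambda)$.
\item The numbers $\epsilon_s:=u_s(a)-\kappa a$ satisfy $\sum_s\epsilon_s=O(\Lambda)$ and
\[
u_{s'}(b)-u_s(b)=\Big(p-1+\frac1p\Big)\epsilon_{s'}-\epsilon_s+O(\Lambda).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Since $1-b=b/p=a$,
\begin{equation}\label{eq:difference}
H_s(b)-H_s(a)=u_s(b)-u_{s'}(b)+p\,u_{s'}(a)-u_s(a)-(p-1)\left(\frac{ka}p+u_{s'}\Big(\frac ap\Big)\right).
\end{equation}
Let $\overline u$ be the mean of the $u_s$, and put $d(r):=\kappa r-\overline u(r)$.
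The function $d$ is convex and nondecreasing, and $d(0)=0$.
Since $ka/p=\kappa(a-a/p)$, the mean of \eqref{eq:difference} over $s$ is
\[
-(p-1)\big(d(a)-d(a/p)\big)\le0.
\]
By hypothesis, each of the numbers \eqref{eq:difference} is at least $-\Lambda$.
Therefore
\begin{equation}\label{eq:equalities}
H_s(b)-H_s(a)=O(\Lambda)\ \text{ for every $s$,}
\qquad\text{and}\qquad
d(a)-d(a/p)=O(\Lambda).
\end{equation}

The function $H_s$ is concave, so the first estimate and the hypothesis give $(i)$.
A concave function lies above its chord.
Hence, if a sum of concave functions is within $O(\Lambda)$ of its chord, then so is each term.
Applied to $H_s$, this gives $(ii)$ on $[a,b]$.
By convexity $d(a/p)\le d(a)/p$, so the second estimate in \eqref{eq:equalities} gives $d=O(\Lambda)$ on $[0,a]$.
It follows that $\sum_s\epsilon_s=O(\Lambda)$, and that $\sum_su_s$ is within $O(\Lambda)$ of its chord on $[0,a]$.
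This gives $(ii)$ on $[0,a]$.
In particular, $u_{s'}(a/p)=u_{s'}(a)/p+O(\Lambda)$.
Substituting this in \eqref{eq:difference} and using \eqref{eq:equalities} completes the proof of $(iii)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:segments}]
Put $M_s:=ka+u_{s'}(a)$.
By \eqref{eq:on-segment}, every $f_L$ has valuation $M_s$ at $\eta_s$, and $H_s(b)=u_s(b)+pM_s$.

\smallskip
\emph{Step 1: The size of $g_\infty$.}
The form $\lambda'f$ is the mean of the $f_L$, so
\begin{equation}\label{eq:trivial}
h+1+u_s(b)\ge M_s
\end{equation}
and $\val_{\eta_s}(g_\infty)\ge M_s$.
As a function of $r\in[a,b]$, the valuation of $f_\infty$ at $y_s(r)$ is strictly decreasing, by \eqref{eq:on-segment}.
That of $\lambda'f$ is nondecreasing.
The two agree for at most one $r$, and for every other $r$,
\[
\val_{y_s(r)}(g_\infty)\le\val_{y_s(r)}(f_\infty).
\]
Both sides are valuations at $\zeta_s(1-r)$ of forms on $X_0$, so they are continuous in $r$.
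Letting $r\to b$ gives $\val_{\eta_s}(g_\infty)=M_s$.

\smallskip
\emph{Step 2: Proof of $(i)$.}
Apply Proposition~\ref{p:lower} with $F=f$ and $n=O(k)$.
It shows that $W\ne0$ and $w_s(b)\le H_s(b)+C\log k$.
The function $w_s$ is nondecreasing, because $W$ is a modular form on $X$.
Together with Lemma~\ref{l:upper}, this gives, for $r\in[a,b]$,
\[
H_s(r)-C\le w_s(r)\le w_s(b)\le H_s(b)+C\log k.
\]
So Lemma~\ref{l:convexity} applies with $\Lambda=O(\log k)$, and $(i)$ follows.

\smallskip
\emph{Step 3: The role of the eigenvalue.}
This step proves
\begin{equation}\label{eq:max}
u_s(b)=\max\{u_s(a),\,M_s-h\}+O(\log k).
\end{equation}
The lower bound follows from \eqref{eq:trivial} and the monotonicity of $u_s$.
For the upper bound, let $\mathbf d$ be the list of the $p-1$ forms $f_i-f_0=g_i-g_0$ with $1\le i\le p-1$, and put
\[
W_0:=\Wr(g_\infty,\mathbf d),\qquad W_1:=\Wr(f_\infty,\mathbf d),\qquad W_2:=\Wr(f,\mathbf d).
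\]
Then $W_0=W_1-\lambda'W_2$.
The relation $\sum_Lg_L=0$ gives $W_0=p\Wr(g_\infty,g_1,\dots,g_{p-1})$.
So $W_0$ descends to $X$, and Proposition~\ref{p:lower} gives
\begin{equation}\label{eq:W0}
\val_{\eta_s}(W_0)\le pM_s+C\log k.
\end{equation}

The forms $W_1$ and $W_2$ are fixed by the stabilizer of $\infty$, so they descend to $X_0$.
Trivialize $\omega$ by $e_s$.
By Lemma~\ref{l:annulus}$(ii)$, the restrictions of $W_1$ and $W_2$ to $\cA_s\cap\{\ell>a\}$ are Laurent series in $t_s$ that converge on $D_s\cap\{v<b\}$.
Denote by $W_j^+$ the sum of the terms of nonnegative degree of $W_j$.
Since $W_0$ is a power series in $t_s$, it follows that $W_0=W_1^+-\lambda'W_2^+$.
For $r\in[a,b)$, the norm of $W_j^+$ at $\xi_s(r)$ is at most the norm of $W_j$ at $y_s(r)$.
It is also at most the norm of $W_j$ at $y_s(a)$.
Letting $r\to b$ gives
\[
\val_{\eta_s}(W_0)\ge\min\left\{\val_{y_s(a)}(W_1),\ h+1+\val_{\eta_s}(W_2)\right\}.
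\]
By multilinearity, Lemma~\ref{l:upper}, and $(i)$,
\begin{align*}
\val_{y_s(a)}(W_1)&\ge H_s(a)-u_s(a)-C\ge pM_s+u_s(b)-u_s(a)-C\log k,\\
\val_{\eta_s}(W_2)&\ge u_s(b)+(p-1)M_s-C.
\end{align*}
Comparing these estimates with \eqref{eq:W0} proves \eqref{eq:max}.

\smallskip
\emph{Step 4: Proof of $(ii)$.}
With $\epsilon_s$ as in Lemma~\ref{l:convexity}, $u_s(a)=\kappa a+\epsilon_s$ and $M_s=\kappa b+\epsilon_{s'}$.
Choose $s$ so that $\epsilon_{s'}$ is as large as possible.
Then \eqref{eq:max} gives
\[
u_{s'}(b)-u_s(b)\le\max\{\epsilon_{s'}-\epsilon_s,\ \epsilon_{s''}-\epsilon_{s'}\}+C\log k=\epsilon_{s'}-\epsilon_s+C\log k.
\]
Since $p-1+1/p>1$, Lemma~\ref{l:convexity}$(iii)$ implies $\epsilon_{s'}\le C\log k$.
The sum of the $\epsilon_s$ is $O(\log k)$, so every $\epsilon_s$ is $O(\log k)$.
Hence, for every $s$,
\[
u_s(a)=\kappa a+O(\log k)
\quad\text{and}\quad
u_s(b)=\max\{\kappa a,\,\kappa b-h\}+O(\log k).
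\]
Since $\kappa(b-a)=k/(p+1)$, the main terms are $k\psi_{\theta(f)}(a)$ and $k\psi_{\theta(f)}(b)$.
The function $\psi_{\theta(f)}$ is affine on $[0,a]$ and on $[a,b]$, so $(ii)$ follows from Lemma~\ref{l:convexity}$(ii)$.
\end{proof}

\section{Distribution of zeros in growing weight}\label{s:proofs}

This section deduces Theorems~\ref{t:size}, \ref{t:zeros}, and~\ref{t:complex}, in this order, from Proposition~\ref{p:segments}.
Keep the notation of Section~\ref{s:segments}, and put $\theta:=\theta(f)$.
Note that $\frac1{2p}<a<\frac12<b$.

If a concave function is within $\Lambda$ of an affine function on an interval, then its one-sided derivatives at a fixed interior point are within $O(\Lambda)$ of the slope of the affine function.
So Proposition~\ref{p:segments} and Lemma~\ref{l:Jensen}$(i)$ give
\begin{equation}\label{eq:radial}
n(f,D_s\cap\{v>r\})=
\begin{cases}
\kappa+O_r(\log k)&\text{if }r\in(0,a),\\
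(1-\theta)\kappa+O_r(\log k)&\text{if }r\in(a,b),
\end{cases}
\end{equation}
and
\begin{equation}\label{eq:few-W}
n\big(W,\{v\ge\tfrac12\}\big)=O(\log k).
\end{equation}
Since $n(f,X)=\kappa\,\#S$, it also follows that
\begin{equation}\label{eq:outer}
n(f,\{v\le r\})=O_r(\log k)\quad\text{for }r\in(0,a).
\end{equation}

The estimate \eqref{eq:few-W} controls $f$ on a larger set than $\{v\ge\frac12\}$, for the following reason.
By Lemma~\ref{l:annulus}$(i)$, every point $x'$ with $\frac1{2p}\le v(x')\le\frac12$ is the image under $\pi_2$ of a point where $\ell=v(x')$.
By Proposition~\ref{p:annulus}, $v\circ\pi_1\ge\frac12$ at that point.
Thus
\begin{equation}\label{eq:cover}
\big\{\tfrac1{2p}\le v\le\tfrac12\big\}\subset\pi_2\big(\pi_1^{-1}\{v\ge\tfrac12\}\big).
\end{equation}

\subsection{Proof of Theorem~\ref{t:size}}

Proposition~\ref{p:segments}$(ii)$ gives $\val_{x^*}(f)=k\psi_\theta(v(x))+O(\log k)$, and $E_f(x)\ge0$.
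So it remains to prove, for nonclassical $x$, that
\begin{equation}\label{eq:excess}
E_f(x)\le C(1+\rho(x))\log k.
\end{equation}
If $v(x)\le\frac1{2p}$, this follows from \eqref{eq:outer} and Lemma~\ref{l:Jensen}$(iii)$.

Suppose that $x\in D_s$ and $v(x)\ge\frac12$, and put $r:=\hv(x)$.
By \eqref{eq:few-W}, Lemma~\ref{l:Jensen}$(iii)$, and Proposition~\ref{p:segments}$(i)$,
\[
\val_x(W)\le H_s(r)+C(1+\rho(x))\log k.
\]
By Proposition~\ref{p:annulus} and Lemma~\ref{l:annulus}$(ii)$, there is $y\in Y$ over $x$ such that $\ell(q_\infty(y))=1-r$ and $\ell(q_i(y))=r/p$ for $i\in\Fp$.
Put $x_L:=\pi_2(q_L(y))$, so that $x_L^*=\xi_{s'}(\ell(q_L(y)))$.
Lemma~\ref{l:upper} and \eqref{eq:translate} give
\[
\val_x(W)\ge H_s(r)+E_f(x)+\sum_{L\ne0}E_f(x_L)-C(1+\rho(x)).
\]
All the excesses are nonnegative, so each is at most $C(1+\rho(x))\log k$.
This proves \eqref{eq:excess} when $v(x)\ge\frac12$.

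Replacing $y$ by its image under an element of order $p$ that fixes $\infty$ gives the same bound for $E_f(x_0)$.
Hence $E_f(x')\le C(1+\rho(x))\log k$ for every $x'\in\pi_2(\pi_1^{-1}(x))$.
By Lemma~\ref{l:annulus}$(iii)$, $\rho(x)\le\rho(x')+2$.
In view of \eqref{eq:cover}, this proves \eqref{eq:excess} at the remaining points.
\qed

\subsection{Proof of Theorem~\ref{t:zeros}}

The main point is the following lemma.

\begin{lemma}\label{l:compact}
For every compact subset $\mathcal K$ of $X$ disjoint from $\Xi$, $n(f,\mathcal K)=O_{\mathcal K}(\log k)$.
\end{lemma}

\begin{proof}
It suffices to find, for each $x\notin\Xi$, a neighborhood of $x$ that is independent of $f$ and contains $O_x(\log k)$ zeros.
If $x=x^*$, then $v(x)<a$ or $a<v(x)<b$, and such a neighborhood is provided by \eqref{eq:outer} or \eqref{eq:radial}.
If $x\ne x^*$, choose a closed disc $D'\subset D(x)$ that contains $x$ in its interior, and let $x'$ be its boundary point.
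Lemma~\ref{l:Jensen}$(iii)$ and \eqref{eq:excess} give
\[
n(f,D')\le\frac{E_f(x')}{\rho(x')-\rho(x^*)}=O_x(\log k).\qedhere
\]
\end{proof}

For each $s$, let $U_s\subset D_s\cap\{\frac1{2p}<v<\frac12\}$ and $U_s'\subset D_s\cap\{v>\frac12\}$ be open neighborhoods of $\xi_s(a)$ and $\xi_s(b)$.
By Lemma~\ref{l:compact}, there are $O(\log k)$ zeros outside the union of these sets.
Then \eqref{eq:radial} gives
\[
n(f,U_s)=\theta\kappa+O(\log k)
\quad\text{and}\quad
n(f,U_s')=(1-\theta)\kappa+O(\log k),
\]
with constants that depend on the neighborhoods.
Given $U$ as in Theorem~\ref{t:zeros}, choose each neighborhood either inside $U$ or disjoint from $U$.
This gives the first assertion.
The neighborhoods can be taken arbitrarily small, which gives the weak convergence.
\qed

\subsection{Proof of Theorem~\ref{t:complex}}

Choose a multiple $N\ge5$ of $M$ that is prime to $p$, and a field isomorphism $\C\cong\Cp$.
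Then $f$ becomes a $T_p$-eigenform on $X$.
The group $\Gamma_1(N)$ acts freely on $\HH$, so multiplicities on $\HH$ and on $X$ agree.
It is therefore enough to bound the corresponding sums over the classical points of $X$.

Let $x$ be a classical point with $v(x)\ge\frac12$.
Since $W\ne0$, the span of $f$ and the $f_L$ has dimension $p+1$.
Up to a nonzero constant, $W$ is the Wronskian of any basis of this space.
If a nonzero element of the space vanishes to order $m$ at a point over $x$, complete it to a basis.
The Wronskian involves derivatives of order at most $p$, so $W$ vanishes at $x$ to order at least $m-p$.
Apply this to $f$ and to the $f_L$.
The maps $\pi$ and $\pi_2\circ q_L$ are \'etale over $x$, so
\[
\mult_z(f)-p\le\mult_x(W)\quad\text{for every }z\in\{x\}\cup\pi_2(\pi_1^{-1}(x)).
\]
There are at most $p+2$ such points $z$ for each $x$.
By \eqref{eq:cover}, every classical point with $v\ge\frac1{2p}$ is among them for some $x$.
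The first estimate of the theorem follows from \eqref{eq:few-W} and \eqref{eq:outer}.

The position of CM points is described in \cite[Section~4]{HMR21}; see also \cite{Gro86}.
Let $x$ be a CM point, and let $p^m$ be the exact power of $p$ that divides its conductor.
If $p$ splits in the CM field, then $v(x)=0$.
If $p$ ramifies, then $v(x)=\frac1{2p^m}$.
If $p$ is inert, then $v(x)=1$ for $m=0$ and $v(x)=b/p^m$ for $m\ge1$; moreover, a point with $m=1$ is $p$-isogenous to one with $m=0$.
So all CM points belong to the compact set
\[
\mathcal K:=\big\{v\le\tfrac1{2p}\big\}\cup\big\{v=\tfrac12\big\}\cup\{v=1\}\cup\pi_2\big(\pi_1^{-1}\{v=1\}\big).
\]
The first three sets are disjoint from $\Xi$.
On $\pi_1^{-1}\{v=1\}$ one has $\ell=a$.
By Lemma~\ref{l:annulus}, the only points with $\ell=a$ that $\pi_2$ maps into $\Xi$ are the $\zeta_s(a)$, and $v\circ\pi_1=b$ at these points.
Thus $\mathcal K$ is disjoint from $\Xi$, and the second estimate follows from Lemma~\ref{l:compact}.
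\qed

\section{Distribution of zeros in growing slope}\label{s:overconvergent}

This section proves Theorem~\ref{t:overconvergent}.
From now on, constants may also depend on the fixed weight $k$.
Let $f$ be an overconvergent eigenform with $U_p$-eigenvalue $\lambda$ and slope $h$.
There are finitely many such forms of bounded slope, because $U_p$ is compact.
So assume throughout that $h$ is large.

By the $q$-expansion principle, $\val_\xi(f)=0$.
For $r\in[0,b)$, put $u_s(r):=\val_{\xi_s(r)}(f)$, and put $M_s:=ka+u_{s'}(a)$ as before.
After multiplication by a power of the Hasse invariant, the reduction of $f$ is a normalized cuspidal eigenform modulo $p$ that is killed by $U_p$.
In all weights together, there are only finitely many systems of eigenvalues modulo $p$ for the Hecke operators of index prime to $p$ \cite[Theorem~3.4]{Edi92}.
Hence the reduction of $f$ belongs to a finite set that is independent of $f$.
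By Lemma~\ref{l:Jensen}, $n(f,\{v=0\})=O(1)$ and $u_s'(0)=O(1)$.
Since $u_s$ is concave, there is a constant $C_0$ such that
\begin{equation}\label{eq:slopes}
\text{all the slopes of every $u_s$ are at most $C_0$.}
\end{equation}

Over $D_s\cap\{v>a\}$ one has $\ell<b$, so all the translates $f_L$ are defined there.
The section
\[
W:=\Wr(f_0,f_\infty,f_1,\dots,f_{p-1})
\]
is fixed by $G$, so it descends to the disc $D_s\cap\{v>a\}$.
Put $w_s(r):=\val_{\xi_s(r)}(W)$.

\begin{lemma}\label{l:overconvergent}
Each $u_s$ extends continuously to $[0,b]$, and
\[
h+u_s(b)=M_s+O(1)
\quad\text{and}\quad
w_s(b)\le(p+1)M_s+C\log h.
\]
\end{lemma}

\begin{proof}
Put $\Phi:=\sum_Lf_L$ and $\Psi_L:=\Phi-f_L$.
The section $\Psi_\infty$ descends to the annulus $\cA_s\cap\{a/p<\ell<b\}$.
By the definition of $U_p$, it equals $p\lambda f$ where $\ell>a$.
Hence $u_s$ extends continuously to $b$, and $\val_{\eta_s}(\Psi_\infty)=h+1+u_s(b)$.
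At $\eta_s$, every $f_L$ has valuation $M_s$, and the $\Psi_L$ all have the same valuation by Lemma~\ref{l:fixed}.
The identities $\Psi_\infty=\sum_{i\in\Fp}f_i$ and $pf_\infty=\sum_L\Psi_L-p\Psi_\infty$ give
\begin{equation}\label{eq:Psi}
M_s\le\val_{\eta_s}(\Psi_\infty)\le M_s+1.
\end{equation}
This proves the first estimate.
It is a quantitative form of the injectivity of $U_p$ on forms that converge beyond $v=a$; compare with \cite{BC06}.

By \eqref{eq:slopes}, $M_s\le C$, so $u_s(b)\le C-h$.
Since $u_s$ is concave and $h$ is large, its slopes near $b$ are less than $-|k|-C_0$.
By \eqref{eq:on-segment} and \eqref{eq:slopes}, the slopes of $r\mapsto\val_{y_s(r)}(f_\infty)$ are at least $-|k|-C_0$.
As in Step~1 of the proof of Proposition~\ref{p:segments}, it follows that there is no cancellation at $\eta_s$ between constant multiples of $\Psi_\infty$ and $f_\infty$.
Put $g_L:=f_L-\Phi/(p+1)$.
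Then $\Phi=f_\infty+\Psi_\infty$ and $(p+1)g_\infty=pf_\infty-\Psi_\infty$.
So, by \eqref{eq:Psi}, the valuations of $\Phi$ and $g_\infty$ at $\eta_s$ belong to $[M_s,M_s+1]$.

To apply Proposition~\ref{p:lower}, it is necessary to approximate $f$ by a rational section.
By concavity, $u_s(b)\le p\,u_s(a)$ for every $s$.
So the first estimate gives $p\,u_s(a)\ge u_{s'}(a)-h-C$.
Taking $s$ with $u_s(a)$ minimal shows that all the $u_s(a)$ are $O(h)$.
Hence so are the $u_s(b)$, and $u_s=O(h)$ on $[0,b]$.
Now fix $s$, and write $f=e_{s'}^k\sum_{j\in\Z}c_jt_{s'}^j$ on $D_{s'}\cap\{v<b\}$.
Use the inequality $\ord(c_j)+jr\ge u_{s'}(r)$ with $r=a/2$ for $j>0$, and with $r=1/2$ for $j<0$.
It shows that, for some $J=O(h)$, the rational section $\widehat f:=e_{s'}^k\sum_{|j|\le J}c_jt_{s'}^j$ satisfies
\[
\val_{\eta_s}(f_L-\widehat f_L)\ge M_s+h\quad\text{for every }L\in\PP.
\]

Define $\widehat\Phi$, $\widehat g_L$, and $\widehat W$ from $\widehat f$ as $\Phi$, $g_L$, and $W$ are defined from $f$.
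At $\eta_s$, the sections $\widehat\Phi$ and $\widehat g_\infty$ have the same valuations as $\Phi$ and $g_\infty$.
Moreover, $\widehat W=\Wr(\widehat\Phi,\widehat g_\infty,\widehat g_1,\dots,\widehat g_{p-1})$.
Proposition~\ref{p:lower}, with $n=O(h)$, gives
\[
\val_{\eta_s}(\widehat W)\le(p+1)M_s+C\log h.
\]
By multilinearity and Lemma~\ref{l:upper}, $\val_{\eta_s}(W-\widehat W)\ge(p+1)M_s+h-C$.
Since $h$ is large, the second estimate follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:overconvergent}]
Define $H_s$ by \eqref{eq:H}.
For $r\in(a,b)$, the eigenvalue equation gives $W=p\lambda\Wr(f,f_\infty,f_1,\dots,f_{p-1})$ near $y_s(r)$.
By Lemma~\ref{l:overconvergent}, $(p+1)M_s=h+H_s(b)+O(1)$.
So Lemmas~\ref{l:upper} and~\ref{l:overconvergent} give
\[
h+H_s(r)-C\le w_s(r)\le w_s(b)\le h+H_s(b)+C\log h.
\]
By continuity, the hypothesis of Lemma~\ref{l:convexity} holds on $[a,b]$ with $\Lambda=O(\log h)$.
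That lemma gives $\sum_su_s(a)=O(\log h)$.
Together with \eqref{eq:slopes}, this implies $u_s(a)=O(\log h)$ for every $s$.
Then Lemma~\ref{l:overconvergent} gives $u_s(b)=-h+O(\log h)$.
By Lemma~\ref{l:convexity}$(ii)$,
\[
u_s(r)=-\frac{p+1}{p-1}\,h\max\{0,r-a\}+O(\log h)\quad\text{for }r\in[0,b].
\]
Since $u_s'(0)=O(1)$, Lemma~\ref{l:Jensen}$(i)$ yields
\begin{equation}\label{eq:radial-oc}
n(f,D_s\cap\{v\le r\})=
\begin{cases}
O_r(\log h)&\text{if }r\in(0,a),\\
\frac{p+1}{p-1}\,h+O_r(\log h)&\text{if }r\in(a,b).
\end{cases}
\end{equation}

It remains to study the circles $v=a$.
By Lemma~\ref{l:convexity}$(i)$, the function $w_s$ varies by $O(\log h)$ on $(a,b]$.
So $W$ has $O(\log h)$ zeros in $D_s\cap\{v\ge b\}$.
Let $x$ be a nonclassical point of this disc, and let $y\in Y$ lie over $x$.
Then $\ell(q_L(y))=a$ for every $L$.
Lemmas~\ref{l:upper}, \ref{l:Jensen}$(iii)$, and~\ref{l:overconvergent} give
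\[
\sum_{L\in\PP}E_f\big(\pi_2(q_L(y))\big)\le\val_x(W)-(p+1)M_s+C(1+\rho(x))\le C(1+\rho(x))\log h.
\]
By Lemma~\ref{l:annulus}, every nonclassical point $x'$ with $v(x')=a$ has the form $\pi_2(q_L(y))$ for such a point $y$, and $\rho(x)\le\rho(x')+2$.
Hence $E_f(x')\le C(1+\rho(x'))\log h$.

Combine this bound with \eqref{eq:radial-oc} and $n(f,\{v=0\})=O(1)$.
The proof of Lemma~\ref{l:compact} then shows that every compact subset of $\{v<b\}$ disjoint from $\Xi$ contains $O(\log h)$ zeros of $f$.
Choose an open neighborhood of each $\xi_s(a)$ in $D_s\cap\{v<\frac12\}$ that is either inside $U$ or disjoint from $U$.
By \eqref{eq:radial-oc}, each of these neighborhoods contains $\frac{p+1}{p-1}h+O(\log h)$ zeros.
The rest of the closure of $U$ contains $O(\log h)$ zeros, and the theorem follows.
\end{proof}

\end{document}
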